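\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{A Width-Independent Parallel Algorithm\\ for Positive Hyperbolic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conic program is positive if all of its data lie in the cone. Luby and Nisan showed that positive linear programs can be approximated in polylogarithmic parallel time, whatever their width, and Jain and Yao showed the same for positive semidefinite programs. We prove this for every hyperbolicity cone, including those that have no semidefinite description. For $m$ constraints and a hyperbolic polynomial of degree $n$, our deterministic algorithm finds primal and dual solutions within a factor $1+\ve$ of each other in $O(\ve^{-1}\log^2(mn/\ve)\log^2(1/\ve))$ iterations. It needs only black-box evaluations of the polynomial. Given a circuit for the polynomial, it uses a number of operations nearly linear in the input size and in $1/\ve$. Up to logarithmic factors this is the rate recently shown to be optimal for linear programs in the deterministic matrix-vector model. We also show that hyperbolicity cannot be weakened to self-concordance. If the cone is given by a general barrier with parameter $\nu$, then even a $\nu^{\Omega(1)}$-approximation of a positive program needs $\nu^{\Omega(1)}$ parallel rounds.
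\end{abstract}

\section{Introduction}

The number of iterations of a general method for convex programming is polynomial either in the size of the cone or in a `width' that measures the scale of the data. Two classes of programs are well known to escape both bounds. Luby and Nisan~\cite{LN} approximated positive linear programs in parallel time polylogarithmic in their size, and Jain and Yao~\cite{JY} did so for positive semidefinite programs. Later work lowered the dependence on the accuracy $\ve$. For semidefinite programs the bound of~\cite{JY} was improved in~\cite{PTZ,ALO}, and the published bounds known to us grow at least as $1/\ve^2$. For linear programs Diakonikolas and Kornowski~\cite{DK} recently reached $\widetilde O(1/\ve)$ iterations. They also proved that a deterministic algorithm needs $\Omega(\ve^{-1}\log(1/\ve))$ products with the constraint matrix, already on instances of size $\poly(1/\ve)$.

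Jain and Yao were looking for a large class of programs with this behaviour. We ask how large the class is, that is, which property of a cone makes its positive programs parallelizable. Let $K\subseteq\R^d$ be a closed convex cone and let $K^*$ be the set of linear functionals that are non-negative on $K$. A \emph{positive program} over $K$ is the following pair, where $c$ lies in the interior of $K$, $a_1,\dots,a_m\in K$ and $b_1,\dots,b_m\ge0$.
\begin{center}
\begin{minipage}[t]{2.6in}
\centerline{\underline{Primal problem $P$}}\vspace{-5mm}
\begin{align*}
\text{minimize:}\quad & s(c)\\
\text{subject to:}\quad & s(a_i)\ge b_i\quad (i\in[m]),\\
& s\in K^*.
\end{align*}
\end{minipage}\hspace{10mm}
\begin{minipage}[t]{2.6in}
\centerline{\underline{Dual problem $D$}}\vspace{-5mm}
\begin{align*}
\text{maximize:}\quad & \textstyle\sum_i b_iy_i\\
\text{subject to:}\quad & \textstyle c-\sum_i y_ia_i\in K,\\
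& y\ge0.
\end{align*}
\end{minipage}
\end{center}

A homogeneous polynomial $h$ of degree $n$ on $\R^d$ is \emph{hyperbolic} with respect to $e$ if $h(e)\ne0$ and, for every $x\in\R^d$, the polynomial $t\mapsto h(te-x)$ has only real roots. These roots $\lambda_1(x)\ge\dots\ge\lambda_n(x)$ are the \emph{eigenvalues} of $x$, and $K=\{x:\lambda_n(x)\ge0\}$ is the \emph{hyperbolicity cone}. The product of the coordinates gives the setting of~\cite{LN}, and the determinant gives that of~\cite{JY}. Our main result covers every $h$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given $\ve\in(0,\frac12]$ and a positive program with finite optimum over the hyperbolicity cone of $h$, outputs feasible solutions $s,y$ with $s(c)\le(1+\ve)\sum_ib_iy_i$. The number of its iterations is
\[
O\Big(\frac1\ve\,\log^2\frac{mn}{\ve}\,\log^2\frac1\ve\Big).
\]
It can be implemented in either of the following ways.
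\begin{enumerate}
\item Each iteration accesses $h$ through one parallel batch of $O(dn^2)$ evaluations. If the input is rational of length $N\ge n$, and $h$ can be evaluated at rational points in $\mathrm{NC}$, then the parallel time is $\ve^{-1}\polylog(N/\ve)$ with $\poly(N/\ve)$ processors.
\item If $h$ is given by a division-free arithmetic circuit of size $S$, and the $a_i$ have $Z$ non-zero coordinates in total, then $(S+Z+m+d)\,\ve^{-1}\polylog(mn/\ve)$ arithmetic operations and comparisons suffice.
\end{enumerate}
\end{theorem}

Hyperbolic programming was introduced by G\"uler~\cite{Guler}, who showed that interior point methods solve it in $O(\sqrt n\log(1/\ve))$ iterations. Renegar~\cite{Renegar} gave an accelerated first-order method whose iteration count is proportional to a geometric condition number. The multiplicative weights method of~\cite{ZVTL}, for the special case of symmetric cones, depends on a width. We know of no earlier polylogarithmic width-independent bound for general hyperbolicity cones.

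Theorem~\ref{thm:main} cannot be obtained by rewriting the program as a semidefinite one. By the recent disproof of the projected Lax conjecture~\cite{OAI}, some hyperbolicity cones are not linear images of spectrahedra, and the same then holds for the feasible sets of some positive programs (Appendix~\ref{sec:deferred}). The theorem also gives fast algorithms for familiar cones. For example, consider a packing linear program in which each row is only known to lie in an ellipsoid of non-negative vectors. Its robust version is a positive program for a product of Lorentz forms, so it is solved with nearly linear work and $\widetilde O(1/\ve)$ iterations.

The analysis of interior point methods uses only that $-\ln|h|$ is a self-concordant barrier, and so applies to all convex cones. One might hope that Theorem~\ref{thm:main} extends in the same way. Our second result, Theorem~\ref{thm:lower}, shows that it does not. Positivity together with self-concordance still requires polynomially many rounds.

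Our algorithm starts from the linear coupling of a gradient step with a multiplicative step, with truncated gradients, that Allen-Zhu and Orecchia~\cite{AO} used in their sequential solver for linear programs. The potential is a derivative of logarithmic order of the barrier. For matrices it is the trace of a power of a resolvent, a potential familiar from spectral sparsification~\cite{BSS,ALiO}.

There are two difficulties. The first is that a hyperbolicity cone has no product and no eigenvectors. The spectral projections and the decomposition into invariant planes used in~\cite{JY} are therefore unavailable. The Helton--Vinnikov theorem transfers matrix inequalities to hyperbolic polynomials (see~\cite{LPR}), but only those that involve two vectors besides $e$. We therefore prove an inequality for a single step inside the cone. We then use convexity to reduce a general step to a few such steps, grouping coordinates by sign and magnitude. A similar grouping appears for linear programs in~\cite{WMMR}.

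The second difficulty is that the accelerated step can be taken in all coordinates at once only if the auxiliary sequence of the method is feasible up to a constant factor. Nothing in linear coupling ensures this. We add a second potential which acts on the auxiliary sequence alone and is negligible unless that sequence is far from feasible. Its gradient enters the multiplicative step and is added to the primal solution. The main point of the analysis is that this addition is paid for by the progress of the auxiliary sequence.

Section~\ref{sec:alg} gives the algorithm and Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}. Section~\ref{sec:lower} gives the lower bound. The normalization of the input and two short arguments are in the Appendix.

\section{Algorithm}\label{sec:alg}

Let $\tau_i=\sum_j\lambda_j(a_i)$. By Appendix~\ref{sec:transform} we may assume that the program is in \emph{special form}:
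\[
c=e,\qquad b_1=\dots=b_m=1,\qquad \min_i\tau_i=1 .
\]
For $y\in\R^m$ write $Ay=\sum_iy_ia_i$ and $|y|=\sum_iy_i$. Then $D$ asks to maximize $|y|$ subject to $y\ge0$ and $\lambda_1(Ay)\le1$. We call its optimum $\opt$. We may also assume that $\ve\le2^{-8}$ and that $1/\ve$ is a power of two.

The parameters are
\[
L=2+2\log_2\frac1\ve,\qquad \gamma=\frac1{5000\,\ell},\qquad \alpha=\frac{\gamma\ve}{3000\,\ell L},\qquad T=\frac1\alpha\log_2\frac1\ve,
\]
where $\ell$ is the least positive integer for which
\begin{equation}\label{eq:ell}
(4/3)^\ell>mn\ell/\alpha .
\end{equation}
Thus $\ell=O(\log(mn/\ve))$. For a level $\theta$ and a margin $\mu>0$ define
\[
\varphi_{\theta,\mu}(x)=\frac\mu\ell\sum_{j=1}^n\Big(\frac{\mu}{\theta+\mu-\lambda_j(x)}\Big)^{\ell}
\qquad\text{on the domain }\{x:\lambda_1(x)<\theta+\mu\}.
\]
Let $[t^\ell]$ denote the $\ell$-th Taylor coefficient at $t=0$, and put $x(t)=(\theta+\mu-t)e-x$. Since $h(x(t))=h(e)\prod_j(\theta+\mu-\lambda_j(x)-t)$, we have $\varphi_{\theta,\mu}(x)=-\mu^{\ell+1}[t^\ell]\ln|h(x(t))|$. So $\varphi_{\theta,\mu}$ is a rational function, and its derivative at $x$ is the linear functional
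\begin{equation}\label{eq:grad}
\nabla\varphi_{\theta,\mu}(x)=\mu^{\ell+1}\,[t^\ell]\,\frac{\nabla h(x(t))}{h(x(t))}.
\end{equation}
Our two potentials are $\Phi=\varphi_{1,\ve}$ and $\Psi=\varphi_{21,1}$. The algorithm appears in Figure~\ref{fig:alg}. We have not tried to optimize the constants.

\begin{figure}[!ht]
\noindent\hrulefill

{\small
\noindent{\bf Input:} A positive hyperbolic program in special form and an accuracy $\ve$.

\noindent{\bf Output:} $s^*$ feasible for $P$ and $y^*$ feasible for $D$.
\begin{enumerate}
\item Set $y_{0,i}=z_{0,i}=\ve/(m\tau_i)$ for all $i\in[m]$.
\item For $t=0,1,\dots,T-1$:
\begin{enumerate}
\item Let $w_t=(1-\alpha)y_t+\alpha z_t$, \ $s_t=\nabla\Phi(Aw_t)$ and $r_t=\nabla\Psi(Az_t)$.
\item For all $i$, round $s_t(a_i)$ and $r_t(a_i)$ down to multiples $\hat g_i$ and $\hat q_i$ of $\ve$. Put
\[
\xi_i=\min(\hat g_i,2)-1,\qquad \zeta_i=\min(\hat q_i,2).
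\]
\item If $z_{t,i}\le z_{0,i}$ and $\xi_i+\zeta_i>0$, call $i$ \emph{frozen} in this iteration and reset $\xi_i=\zeta_i=0$.
\item For all $i$, set
\[
y_{t+1,i}=w_{t,i}-(1+\gamma)\,\alpha\,\xi_i\,z_{t,i},\qquad
z_{t+1,i}=z_{t,i}\,(1+2\gamma\ve)^{-(\xi_i+\zeta_i)/\ve}.
\]
\end{enumerate}
\item Let $\omega_t=\alpha(1-\alpha)^{T-1-t}$ and $\bar s=\sum_{t=0}^{T-1}\omega_t(s_t+r_t)$.
\item Output $s^*=\bar s/(1-2\ve)$ and $y^*=y_T/(1+\ve)$.
\end{enumerate}}
\noindent\hrulefill
\caption{Algorithm}\label{fig:alg}
\end{figure}

\section{Analysis}\label{sec:analysis}

Throughout this section let $\eta=\ve^{-1}\ln(1+2\gamma\ve)$. Then $\gamma\le\eta\le2\gamma$, and Step 2(d) multiplies $z_{t,i}$ by $\exp(-\eta(\xi_i+\zeta_i))$. The choice of parameters and~\eqref{eq:ell} give
\begin{equation}\label{eq:small}
\alpha\ell/\eta\le\ve,\qquad n2^{-\ell}\le\ve,\qquad \ln(44mn/\ve)\le\ell,\qquad \ell\ge22 .
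\end{equation}
We use two facts about a polynomial $h$ that is hyperbolic with respect to $e$.

\begin{fact}[\cite{Garding}]\label{fact:garding}
The hyperbolicity cone $K$ is closed and convex. The polynomial $h$ is hyperbolic with respect to every interior point of $K$, with the same cone.
\end{fact}

\begin{fact}[\cite{HV,LPR}]\label{fact:hv}
For all $x,u\in\R^d$ there are real symmetric $n\times n$ matrices $X,U$ such that $h(t_0e+t_1x+t_2u)=h(e)\det(t_0I+t_1X+t_2U)$ for all real $t_0,t_1,t_2$. In particular $t_1x+t_2u$ and $t_1X+t_2U$ have the same eigenvalues.
\end{fact}

Since $\lambda_1(x)=\min\{t:te-x\in K\}$, the function $\lambda_1$ is sublinear, and it is monotone in the order given by $K$. For the same reason $s(x)\le\lambda_1(x)s(e)$ for $s\in K^*$, which gives weak duality. The sum of the eigenvalues of $x$ equals $\nabla h(e)(x)/h(e)$ and so is linear in $x$. Hence for all $y\ge0$,
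\begin{equation}\label{eq:basic}
\lambda_1(Ay)\le\sum_iy_i\tau_i\le n\lambda_1(Ay),\qquad |y|\le\opt\cdot\lambda_1(Ay),\qquad 1\le\opt\le n .
\end{equation}
In particular $\lambda_1(Az_0)\le\ve$.

\subsection{Optimality}

The first lemma collects what we need to know about the potentials. It is the only place where Fact~\ref{fact:hv} is used.

\begin{lemma}\label{lem:smooth}
The function $\varphi=\varphi_{\theta,\mu}$ is convex. Let $\lambda_1(x)\le\theta+\mu/2$, and put $s=\nabla\varphi(x)$, $p=8\ell/\mu$ and $W_j=\big(\mu/(\theta+\mu-\lambda_j(x))\big)^{\ell+1}$.
\begin{enumerate}
\item We have $s\in K^*$, \ $s(e)=\sum_jW_j$ and $s(x)=\sum_j\lambda_j(x)W_j$.
\item Let $u_1,\dots,u_k\in K$ satisfy $pk\lambda_1(u_j)\le1$, and let $\sigma_1,\dots,\sigma_k\in\{-1,1\}$. Then $x+\sum_j\sigma_ju_j$ lies in the domain of $\varphi$, and
\[
\varphi\Big(x+\sum_j\sigma_ju_j\Big)\le\varphi(x)+\sum_j\big(\sigma_j+pk\lambda_1(u_j)\big)\,s(u_j).
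\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be in the domain, let $u\in\R^d$, and take $X,U$ from Fact~\ref{fact:hv}. Put $\psi(t)=\varphi(x+tu)$ and $M=\mu((\theta+\mu)I-X-tU)^{-1}$. While $x+tu$ is in the domain, $M$ is positive definite, $\psi=\frac\mu\ell\tr M^\ell$ and $dM/dt=MUM/\mu$. Therefore
\[
\psi'=\tr M^{\ell+1}U,\qquad \psi''=\frac1\mu\sum_{j=1}^{\ell+1}\tr M^jUM^{\ell+2-j}U .
\]
In an eigenbasis of $M$, with eigenvalues $m_a$, the $j$-th trace is $\sum_{a,b}m_a^jm_b^{\ell+2-j}U_{ab}^2$. This is non-negative, so $\varphi$ is convex. By the weighted arithmetic-geometric mean inequality and the symmetry of $U$, it is at most $\tr M^{\ell+2}U^2$.

If $u\in K$ then $U$ is positive semidefinite, so $\psi'\ge0$. This shows $s\in K^*$. The formulas for $s(e)$ and $s(x)$ follow from $\lambda_j(x+te)=\lambda_j(x)+t$ and $\lambda_j((1+t)x)=(1+t)\lambda_j(x)$.

For part 2, first let $k=1$, $u=u_1$ and $\kappa=p\lambda_1(u)\le1$. For $|t|\le1$ we have $\lambda_1(x+tu)\le\theta+\mu/2+\mu/8$. So $x+tu$ is in the domain and $M\preceq4I$. Since also $U^2\preceq\lambda_1(u)U$,
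\[
\psi''\le\frac{\ell+1}\mu\,\lambda_1(u)\tr M^{\ell+2}U\le\frac{4(\ell+1)}\mu\,\lambda_1(u)\,\psi'\le\kappa\psi' .
\]
Hence $\psi'(t)\le\exp(\kappa t)s(u)$ and $\psi'(-t)\ge\exp(-\kappa t)s(u)$ for $t\in[0,1]$. Integrating gives $\psi(\pm1)\le\psi(0)+(\pm1+\kappa)s(u)$. For general $k$, the point $x+\sum_j\sigma_ju_j$ is the average of the points $x+\sigma_jku_j$. Apply the case just proved to each of them and use convexity.
\end{proof}

Call time $t$ \emph{safe} if $\lambda_1(Ay_{t'})\le1+\ve/4$ and $\lambda_1(Az_{t'})\le21+1/4$ for all $t'\le t$. Time $0$ is safe. At a safe time $\lambda_1(Aw_t)\le1+\ve/4+22\alpha\le1+\ve/2$. So iteration $t$ is well defined, and Lemma~\ref{lem:smooth} applies to $\Phi$ at $Aw_t$ and to $\Psi$ at $Az_t$. In particular $s_t,r_t\in K^*$, \ $\xi_i\in[-1,1]$ and $\zeta_i\in[0,2]$. We will show that all times are safe.

\begin{claim}\label{claim:pos}
If $t=0$ or time $t-1$ is safe, then $z_t\ge z_0/2$ and $y_t\ge2\alpha z_t$.
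\end{claim}
\begin{proof}
Both inequalities hold at $t=0$. A coordinate of $z$ decreases only when it exceeds its initial value, and it is then multiplied by at least $\exp(-3\eta)\ge1/2$. This gives the first inequality. If the second holds at time $t$, then, as $\zeta_i\ge0$,
\[
y_{t+1,i}-2\alpha z_{t+1,i}\ge\alpha z_{t,i}\big(3-2\alpha-(1+\gamma)\xi_i-2\exp(-\eta\xi_i)\big).
\]
The last factor is concave in $\xi_i$ and positive at $\xi_i=-1$. At $\xi_i=1$ it equals $2(1-\exp(-\eta))-\gamma-2\alpha\ge\frac85\gamma-\gamma-2\alpha>0$.
\end{proof}

For the next two lemmas fix a safe time $t<T$. We drop the subscript $t$ and write $y',z'$ for $y_{t+1},z_{t+1}$. By Claim~\ref{claim:pos}, $Aw$ and $Az$ have non-negative eigenvalues. Define
\[
f(y)=\Phi(Ay)-|y|,\qquad R(z)=\frac1\eta\Big(|z|+\frac14\Psi(Az)\Big),\qquad \Gamma=\sum_i(\xi_i-\xi_i^2)z_i .
\]
The following lemma bounds the effect of the update of $y$ in terms of $\Gamma$.

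\begin{lemma}\label{lem:y}
$Ay'$ lies in the domain of $\Phi$, and
\[
f(y')\le(1-\alpha)f(y)+\alpha\big(\Gamma-(1-3\ve)s(e)+3\ve|z|+\ve\big).
\]
\end{lemma}
\begin{proof}
Let $g_i=s(a_i)$ and $\beta=(1+\gamma)\alpha$. Each non-zero $\xi_i$ has absolute value in $[\ve,1]$. Group the corresponding indices by the sign of $\xi_i$ and by the interval $(2^{-j-1},2^{-j}]$ that contains $|\xi_i|$. This gives $L$ groups, some of which may be empty. For a group $B$ let $u_B=\beta\sum_{i\in B}|\xi_i|z_ia_i$. Since $\lambda_1(Az)\le22$, for every $i\in B$ we have
\[
\frac{8\ell}\ve\,L\,\lambda_1(u_B)\le\frac{8\ell L}{\ve}\cdot2\alpha\cdot2|\xi_i|\cdot22\le\frac\gamma4|\xi_i| .
\]
By Lemma~\ref{lem:smooth}, $Ay'$ is in the domain and
\[
f(y')\le f(w)-\beta\sum_i\Big(\xi_i(g_i-1)-\frac\gamma4\xi_i^2g_i\Big)z_i .
\]
Let $\pi_i=\xi_i(\hat g_i-1)$. It equals $0$ if $i$ is frozen. Otherwise it equals $\xi_i^2$ when $\hat g_i\le2$, and $\hat g_i-1$ when $\hat g_i>2$. In each case $\pi_i\ge0$, \ $\xi_i(g_i-1)\ge\pi_i-\ve$ and $\xi_i^2g_i\le2\pi_i+\ve$. As $\beta(1-\gamma/2)\ge\alpha$ and $\beta(1+\gamma/4)\le2\alpha$, we obtain
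\begin{equation}\label{eq:descent}
f(y')\le f(w)-\alpha\sum_i\pi_iz_i+2\alpha\ve|z| .
\end{equation}

The tangent of $f$ at $w=(1-\alpha)y+\alpha z$ is an affine function whose value at $y$ is at most $f(y)$. Writing out its value at $z$ gives
\begin{equation}\label{eq:couple}
f(w)\le(1-\alpha)f(y)+\alpha\Big(\Phi(Aw)-s(Aw)+\sum_i(g_i-1)z_i\Big).
\end{equation}
With $\lambda_j=\lambda_j(Aw)$ and $W_j$ as in Lemma~\ref{lem:smooth},
\begin{equation}\label{eq:conj}
\Phi(Aw)-s(Aw)+(1-2\ve)s(e)=\sum_jW_j\Big(\frac{1+\ve-\lambda_j}{\ell}+1-\lambda_j-2\ve\Big)\le n2^{-\ell}\le\ve .
\end{equation}
Indeed, the bracket is at most $0$ if $\lambda_j\ge1-\ve$. Otherwise it is at most $2$, and $W_j\le2^{-\ell-1}$.

If $i$ is not frozen, then $g_i-1-\pi_i\le\ve+(\hat g_i-1)(1-\xi_i)=\ve+\xi_i-\xi_i^2$. If $i$ is frozen, then $\xi_i=0$ and $(g_i-1-\pi_i)z_i\le g_iz_{0,i}$. Since $s(Az_0)\le\ve s(e)$, it follows that
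\[
\sum_i(g_i-1-\pi_i)z_i\le\Gamma+\ve|z|+\ve s(e).
\]
Together with \eqref{eq:descent}, \eqref{eq:couple} and \eqref{eq:conj}, this proves the lemma.
\end{proof}

The next lemma shows that the update of $z$ cancels $\Gamma$ and also pays for the functional $r$.

\begin{lemma}\label{lem:z}
$Az'$ lies in the domain of $\Psi$, and
\[
R(z')\le(1-\alpha)R(z)-\Gamma-r(e)+2\ve|z|+\ve .
\]
\end{lemma}
\begin{proof}
Let $q_i=r(a_i)$, $v_i=\xi_i+\zeta_i\in[-1,3]$ and $\delta_i=z_i'-z_i=(\exp(-\eta v_i)-1)z_i$. Then $|\delta_i|\le3\eta z_i$. So the positive and negative parts $\delta^\pm$ of $\delta$ satisfy $8\ell\cdot2\cdot\lambda_1(A\delta^\pm)\le16\ell\cdot66\eta\le1/2$. By Lemma~\ref{lem:smooth} with $k=2$, the point $Az'$ is in the domain and
\[
\Psi(Az')-\Psi(Az)\le\sum_iq_i\big(\delta_i+|\delta_i|/2\big).
\]
Using $v_i^2\le2\xi_i^2+4\zeta_i$ and $\eta\le1/16$, we also have
\[
\delta_i/\eta\le(-v_i+\eta v_i^2)z_i\le\big(-\xi_i+\xi_i^2-\tfrac34\zeta_i\big)z_i .
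\]
Therefore
\[
R(z')-R(z)+\Gamma\le\sum_i\Delta_i,\qquad\text{where}\quad
\Delta_i=-\frac34\zeta_iz_i+\frac{q_i}{4\eta}\Big(\delta_i+\frac{|\delta_i|}2\Big).
\]
There are three cases.
\begin{itemize}
\item If $i$ is not frozen and $\zeta_i<2$, then $\zeta_i\ge q_i-\ve$ and $\delta_i+|\delta_i|/2\le\frac32(\exp(\eta)-1)z_i\le2\eta z_i$. So $\Delta_i\le(\ve-q_i/4)z_i$.
\item If $\zeta_i=2$, then $v_i\ge1$ and $\delta_i\le-\frac45\eta z_i$. So $\Delta_i\le-q_iz_i/10$.
\item If $i$ is frozen, then $\Delta_i=0\le q_i(z_{0,i}-z_i)/10$.
\end{itemize}
Since $r(Az_0)\le\ve r(e)$, summing gives $\sum_i\Delta_i\le-r(Az)/10+\ve r(e)+\ve|z|$.

Now let $\lambda_j=\lambda_j(Az)$ and $W_j=(22-\lambda_j)^{-\ell-1}$. Then
\[
2r(e)-r(Az)/10=\sum_j(2-\lambda_j/10)W_j\le n2^{-\ell}\le\ve,
\]
because a term is positive only when $\lambda_j<20$. Hence
\[
R(z')-R(z)\le-\Gamma-(2-\ve)r(e)+\ve|z|+\ve .
\]
Finally $\Psi(Az)=\frac1\ell\sum_j(22-\lambda_j)W_j\le r(e)$ and $\alpha/\eta\le\ve$, so $\alpha R(z)\le\ve|z|+\ve r(e)$. Adding this to the last display completes the proof.
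\end{proof}

We combine the two lemmas through the quantity $E_t=f(y_t)+\alpha R(z_t)$.

\begin{lemma}\label{lem:energy}
All times $t\le T$ are safe, and $(1-3\ve)\,\bar s(e)\le|y_T|+112\,\ve\,\opt$.
\end{lemma}
\begin{proof}
At a safe time $t<T$ we have $|z_t|\le22\,\opt$ by~\eqref{eq:basic}. Add $\alpha$ times the inequality of Lemma~\ref{lem:z} to that of Lemma~\ref{lem:y}. The terms $\Gamma$ cancel, and $5\ve|z_t|+2\ve\le112\,\ve\,\opt$. So
\begin{equation}\label{eq:energy}
E_{t+1}\le(1-\alpha)E_t+\alpha\big(112\,\ve\,\opt-(1-3\ve)(s_t+r_t)(e)\big).
\end{equation}
Each of $\Phi(Az_0)$, $\Psi(Az_0)$ and $|z_0|$ is at most $\ve$, so $E_0\le2\ve\le112\,\ve\,\opt$.

Suppose time $t<T$ is safe. Then \eqref{eq:energy}, applied at times $0,\dots,t$, gives $E_{t+1}\le112\,\ve\,\opt\le n$. As $Ay_{t+1}$ is in the domain of $\Phi$, we have $|y_{t+1}|\le2n$. Both $\Phi$ and $R$ are non-negative, so
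\[
\Phi(Ay_{t+1})\le3n,\qquad\Psi(Az_{t+1})\le12n\eta/\alpha\le n/\alpha .
\]
On the other hand, if $\lambda_1(x)\ge\theta+\mu/4$, then $\varphi_{\theta,\mu}(x)\ge\frac\mu\ell(4/3)^\ell>\mu n/\alpha$ by~\eqref{eq:ell}. Since $\ve/\alpha\ge3$, time $t+1$ is safe.

Thus \eqref{eq:energy} holds for all $t<T$. Unrolling it gives $E_T\le112\,\ve\,\opt-(1-3\ve)\bar s(e)$, and $E_T\ge-|y_T|$.
\end{proof}

It remains to see that $\bar s$ nearly satisfies every primal constraint. The reason is that no coordinate of $z$ can grow for long.

\begin{lemma}\label{lem:cover}
For all $i\in[m]$, \ $\bar s(a_i)\ge1-2\ve$.
\end{lemma}
\begin{proof}
Let $\chi_t=\ln(2z_{t,i}/z_{0,i})$. By Claim~\ref{claim:pos}, $\chi_t\ge0$. By~\eqref{eq:basic}, $z_{t,i}\le22n/\tau_i$, so $\chi_t\le\ln(44mn/\ve)\le\ell$. Rounding, truncation and freezing can only lower $\xi_i+\zeta_i$. Hence in iteration $t$,
\[
(s_t+r_t)(a_i)\ge1+\xi_i+\zeta_i=1+(\chi_t-\chi_{t+1})/\eta .
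\]
The weights $\omega_t$ increase with $t$, so summation by parts gives $\sum_t\omega_t(\chi_t-\chi_{t+1})\ge-\omega_{T-1}\chi_T\ge-\alpha\ell$. Also $\sum_t\omega_t=1-(1-\alpha)^T\ge1-\ve$. Therefore $\bar s(a_i)\ge1-\ve-\alpha\ell/\eta\ge1-2\ve$.
\end{proof}

\begin{theorem}\label{thm:opt}
$s^*$ is feasible for $P$, $y^*$ is feasible for $D$, and $s^*(e)\le(1+250\ve)|y^*|$.
\end{theorem}
\begin{proof}
Feasibility of $s^*$ follows from $\bar s\in K^*$ and Lemma~\ref{lem:cover}. Feasibility of $y^*$ follows from Claim~\ref{claim:pos} and the safety of time $T$. By weak duality $\opt\le s^*(e)$, so Lemma~\ref{lem:energy} gives $(1-117\ve)s^*(e)\le(1+\ve)|y^*|$. The bound follows since $\ve\le2^{-8}$.
\end{proof}

\subsection{Time complexity}

The algorithm uses only rational operations and comparisons, so it can be run exactly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $\ve$ by the largest power of two that is at most $\ve/256$. Theorem~\ref{thm:opt} then gives the approximation guarantee. The number of iterations is $T=O(\ell^2L^2/\ve)$, as claimed.

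An iteration consists of two products with $A$, two products with its transpose, two evaluations of~\eqref{eq:grad}, and $O(\log(1/\ve))$ further operations for each $i$. Note that the exponent $(\xi_i+\zeta_i)/\ve$ is an integer of absolute value at most $3/\ve$. The transformation to special form needs only $h(e)$, $\nabla h(e)$ and one more product with the transpose of $A$.

For part 1, let $\mathbf 1_k$ be the $k$-th unit vector of $\R^d$. The polynomial $h(x(t)+t'\mathbf 1_k)$ in $t,t'$ is determined by $(n+1)^2$ evaluations. Its coefficients of $t'^0$ and $t'^1$ are $h(x(t))$ and $\partial_kh(x(t))$. So one batch of $O(dn^2)$ evaluations, followed by interpolation and division of power series modulo $t^{\ell+1}$, gives~\eqref{eq:grad}. Both steps amount to solving linear systems, which is in $\mathrm{NC}$~\cite{Csanky}.

The lengths of the numbers stay bounded. Each $z_{t,i}$ is $z_{0,i}$ times a power of $1+2\gamma\ve$ whose exponent is at most $3T/\ve$ in absolute value. Each $y_{t,i}$ is a linear combination of $z_{0,i},\dots,z_{t,i}$ whose coefficients are products of at most $T+1$ rationals of length $O(\log(1/\alpha))$. The functionals $s_t,r_t$ affect later iterations only through $\xi$ and $\zeta$. Hence all numbers have $\poly(N/\ve)$ bits, and an iteration takes parallel time $\polylog(N/\ve)$.

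For part 2, the theorem of Baur and Strassen~\cite{BS} turns the circuit for $h$ into a division-free circuit of size $O(S)$ for $h$ and all its first partial derivatives. Evaluate it at $x(t)$ over the ring $\R[t]/(t^{\ell+1})$, and divide by $h(x(t))$, whose constant term is non-zero. This computes~\eqref{eq:grad} with $O((S+d)\ell^2)$ operations. The products with $A$ and its transpose take $O(Z+m+d)$ operations.
\end{proof}

\section{General barriers}\label{sec:lower}

Let $F$ be a smooth convex function on an open convex set that tends to infinity at the boundary. It is a \emph{$\nu$-self-concordant barrier} if its derivatives along every line satisfy $|F'''|\le2(F'')^{3/2}$ and $(F')^2\le\nu F''$. On a cone it is \emph{logarithmically homogeneous} if $F(tx)=F(x)-\nu\ln t$ for $t>0$. A \emph{query} at a point $x$ reports whether $x$ is in the interior of the cone and, if so, returns the value and all derivatives of $F$ at $x$.

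The function $-\ln|h|$ is such a barrier with $\nu=n$~\cite{Guler}. By~\eqref{eq:grad}, our algorithm makes two queries to it per iteration. The next theorem shows that no comparable algorithm exists for general barriers.

\begin{theorem}\label{thm:lower}
Let $J$ be sufficiently large and $m=J^8$. There are fixed vectors $c,a_1,\dots,a_m\in\R^{m+1}$ and a random cone $K$, with a logarithmically homogeneous $\nu$-self-concordant barrier, $\nu=J^{O(1)}$, such that the following holds. With $b_i=1$ these data always form a positive program. A randomized algorithm that makes at most $2^J$ queries in fewer than $J$ rounds outputs a feasible solution of $D$ of value more than $\frac{16}{J}\opt$ with probability at most $2^{-J}$.
\end{theorem}

We hide a sequence of constraints behind one another, following Nemirovski~\cite{Nem}, and smooth them locally as in~\cite{DG}. The additional work is to keep the program positive and the barrier self-concordant. The notation of this section is independent of Section~\ref{sec:analysis}.

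Let $\delta=1/J^2$. Let $v_1,\dots,v_J\in\R^m$ have independent entries, each equal to $2J/m$ with probability $1/(2J)$ and to $0$ otherwise. Fix a smooth even probability density supported in $[-1,1]$, and let $X,X_1,\dots,X_J$ be independent samples from it. Put $\sigma(t)=\mathbb E\max(t-\delta+\delta X,0)$. This function is smooth, convex and non-decreasing, and $\max(t-\delta,0)\le\sigma(t)\le\max(t,0)$. We apply it to vectors coordinatewise. For $y\in(-\infty,1)^m$ and $k\le J$ define
\[
G_k(y)=\mathbb E_{X_1,\dots,X_k}\max_{j\le k}\Big(\langle v_j,\sigma(y)\rangle-j\delta+\frac\delta8X_j\Big)+\frac\delta m\sum_{i=1}^m\frac1{1-y_i}.
\]
Each $G_k$ is smooth, convex and non-decreasing in every coordinate. Let
\[
Q=\{y\in(-\infty,1)^m:G_J(y)<2\delta\}.
\]
The following lemma is a calculation, which we give in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:sc}
There is a number $M=J^{O(1)}$, independent of $v_1,\dots,v_J$, such that
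\[
F(y)=-16\ln(2\delta-G_J(y))-16M^2\sum_i\ln(1-y_i)
\]
is a $\nu_0$-self-concordant barrier on $Q$, where $\nu_0=16(1+M^2m)$.
\end{lemma}

\begin{fact}[{\cite[Proposition 5.1.4]{NN}}]\label{fact:cone}
There are absolute constants $C_1,C_2$ with the following property. If $F$ is a $\nu_0$-self-concordant barrier on $Q$ and $\nu_0\ge1$, then $C_1F(y/t)-C_2\nu_0\ln t$ is a logarithmically homogeneous $C_2\nu_0$-self-concordant barrier on $\{(t,y):t>0,\ y/t\in Q\}$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $K$ be the closure of the cone in Fact~\ref{fact:cone}, with the barrier given there. Let $c=(1,0)$ and $a_i=(0,-\mathbf 1_i)$. Since $G_J(0)\le\delta/8$, the point $c$ is interior. Since $Q$ is closed under decreasing a coordinate, $a_i\in K$. The problem $D$ is to maximize $\sum_iy_i$ over $y\in[0,1)^m$ with $G_J(y)\le2\delta$.

Each coordinate lies outside the supports of all the $v_j$ with probability at least $1/2$. By Hoeffding's inequality at least $m/4$ coordinates do so, except with probability $\exp(-m/8)$. The vector equal to $1/2$ on these coordinates and $0$ elsewhere has $G_J\le-\frac78\delta+2\delta$. In that event $\opt\ge m/8$.

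Call $y\in(-\infty,1)^m$ \emph{typical} for $v_j$ if $\langle v_j,\sigma(y)\rangle$ is within $\delta/4$ of its mean $\frac1m\sum_i\sigma(y_i)$. As $\sigma(y)\in[0,1]^m$, Hoeffding's inequality shows that a fixed $y$ fails to be typical with probability at most $2\exp(-\delta^2m/(32J^2))=2\exp(-J^2/32)$. Suppose $y$ is typical for $v_k,\dots,v_J$. Then each term with $j>k$ in the maximum defining $G_J(y)$ is at least $\delta/4$ below term $k$, for all values of the $X_j$. So $G_J=G_k$ in a neighbourhood of $y$.

Fix the random choices of the algorithm. The answer to a query $(t,y)$ does not depend on the $v_j$ unless $t>0$ and $y/t\in(-\infty,1)^m$. In that case it depends only on $G_J$ near $y/t$, which we call the query point. Consider the simulated run in which round $k$ is answered using $G_k$ in place of $G_J$. Its query points in round $k$ are independent of $v_k,\dots,v_J$, and its output is independent of $v_J$. Except with probability $2J(2^J+1)\exp(-J^2/32)$, every query point of every round $k$ is typical for $v_k,\dots,v_J$, and the output $y$ is typical for $v_J$ or lies outside $[0,1)^m$. The true run then coincides with the simulated one. If $y$ is feasible,
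\[
2\delta\ge G_J(y)\ge\langle v_J,\sigma(y)\rangle-J\delta\ge\frac1m\sum_iy_i-\frac54\delta-J\delta .
\]
So $\sum_iy_i\le(J+4)\delta m\le2m/J\le\frac{16}J\opt$. For large $J$ the two failure probabilities sum to less than $2^{-J}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALO} Z.~Allen-Zhu, Y.~T. Lee and L.~Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. \emph{SODA}, 2016.
\bibitem{ALiO} Z.~Allen-Zhu, Z.~Liao and L.~Orecchia. Spectral sparsification and regret minimization beyond matrix multiplicative updates. \emph{STOC}, 2015.
\bibitem{AO} Z.~Allen-Zhu and L.~Orecchia. Nearly linear-time packing and covering LP solvers. \emph{Math. Program.} 175, 2019.
\bibitem{BSS} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.
\bibitem{BS} W.~Baur and V.~Strassen. The complexity of partial derivatives. \emph{Theoret. Comput. Sci.} 22, 1983.
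\bibitem{Csanky} L.~Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM J. Comput.} 5, 1976.
\bibitem{DG} J.~Diakonikolas and C.~Guzm\'an. Lower bounds for parallel and randomized convex optimization. arXiv:1811.01903.
\bibitem{DK} J.~Diakonikolas and G.~Kornowski. Nearly-tight oracle complexity of packing and covering linear programs. arXiv:2611.30805, 2026.
\bibitem{Garding} L.~G{\aa}rding. An inequality for hyperbolic polynomials. \emph{J. Math. Mech.} 8, 1959.
\bibitem{Guler} O.~G\"uler. Hyperbolic polynomials and interior point methods for convex programming. \emph{Math. Oper. Res.} 22, 1997.
\bibitem{HV} J.~W. Helton and V.~Vinnikov. Linear matrix inequality representation of sets. \emph{Comm. Pure Appl. Math.} 60, 2007.
\bibitem{JY} R.~Jain and P.~Yao. A parallel approximation algorithm for positive semidefinite programming. \emph{FOCS}, 2011.
\bibitem{LPR} A.~Lewis, P.~Parrilo and M.~Ramana. The Lax conjecture is true. \emph{Proc. Amer. Math. Soc.} 133, 2005.
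\bibitem{LN} M.~Luby and N.~Nisan. A parallel approximation algorithm for positive linear programming. \emph{STOC}, 1993.
\bibitem{Nem} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{J. Complexity} 10, 1994.
\bibitem{NN} Yu.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{OAI} OpenAI. Hyperbolicity cones without semidefinite lifts. Preprint, \texttt{github.com/openai/math}, October 2026.
\bibitem{PTZ} R.~Peng, K.~Tangwongsan and P.~Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.
\bibitem{Renegar} J.~Renegar. Accelerated first-order methods for hyperbolic programming. \emph{Math. Program.} 173, 2019.
\bibitem{WMMR} D.~Wang, M.~Mahoney, N.~Mohan and S.~Rao. Faster parallel solver for positive linear programs via dynamically-bucketed selective coordinate descent. arXiv preprint, 2015.
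\bibitem{ZVTL} J.~Zheng, A.~Varvitsiotis, T.-S. Tan and W.~Lin. A primal-dual framework for symmetric cone programming. arXiv:2405.09157.
\end{thebibliography}

\appendix

\section{Transforming to special form}\label{sec:transform}

By Fact~\ref{fact:garding}, $h$ is hyperbolic with respect to $c$ with the same cone, so we take $e=c$. Indices with $b_i=0$ can be deleted, since their primal constraints always hold and we may set $y_i=0$. If no index remains, then $s=0$ and $y=0$ are optimal.

Compute $\tau_i=\nabla h(e)(a_i)/h(e)$ for the remaining indices. If $\tau_i=0$, then all eigenvalues of $a_i$ vanish. Then $-a_i\in K$ and $D$ is unbounded, which we have excluded. So $\tau=\min_i\tau_i/b_i$ is positive. The vectors $a_i'=a_i/(b_i\tau)$ define a program in special form. Its feasible solutions $s',y'$ correspond to those of the original program through $s=s'/\tau$ and $y_i=y_i'/(b_i\tau)$. This divides both objective values by $\tau$ and so preserves their ratio.

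\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:sc}]
Write $G_J=H_1+H_2$, where $H_2(y)=\frac\delta m\sum_i(1-y_i)^{-1}$. Fix $y\in Q$ and a direction $u$, and let primes denote derivatives along $u$. Put $\rho^2=\sum_iu_i^2/(1-y_i)^2$ with $\rho\ge0$. Then
\[
H_2''=\frac{2\delta}m\sum_i\frac{u_i^2}{(1-y_i)^3},\qquad |H_2'''|\le3\rho H_2''.
\]
The function $\sigma$ and the smoothed maximum are convolutions of $1$-Lipschitz functions with smooth product densities of scale $\Theta(\delta)$. So their partial derivatives of orders one to three are $O(\delta^{-2})$. By the chain rule the third partial derivatives of $H_1$ are at most $J^{O(1)}$ in absolute value, uniformly in $y$ and in the $v_j$. Those that involve a coordinate with $y_i\le0$ vanish, because all derivatives of $\sigma$ vanish there.

Let $\tilde u$ be the restriction of $u$ to the coordinates with $0<y_i<1$. Then $\|\tilde u\|_2\le\rho$ and $\|\tilde u\|_2^2\le\frac m{2\delta}H_2''$. So $|H_1'''|\le J^{O(1)}\|\tilde u\|_2^3\le J^{O(1)}\rho H_2''$. As $H_1''\ge0$, there is $M=J^{O(1)}$ with $M\ge1$ and $|G_J'''|\le M\rho\,G_J''$.

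Let $F_0=F/16$ and $\Delta=2\delta-G_J(y)$. Put $x_1=|G_J'|/\Delta$, $x_2=(G_J''/\Delta)^{1/2}$ and $x_3=M\rho$. Differentiation gives
\begin{align*}
F_0''&=x_1^2+x_2^2+x_3^2,\\
|F_0'''|&\le2x_1^3+3x_1x_2^2+x_3x_2^2+2x_3^3\le8(F_0'')^{3/2},\\
|F_0'|&\le x_1+M\sqrt m\,x_3\le\big((1+M^2m)F_0''\big)^{1/2}.
\end{align*}
Multiplying $F_0$ by $16$ turns these into the two required inequalities. Finally, $G_J$ tends to infinity as some $y_i$ tends to $1$. So $G_J=2\delta$ on the boundary of $Q$, and $F$ tends to infinity there.
\end{proof}

A set has a \emph{semidefinite lift} if it equals $\{x:\exists v,\ B_0+B(x,v)\succeq0\}$ for a symmetric matrix $B_0$ and a linear map $B$ into symmetric matrices. By~\cite{OAI}, some hyperbolicity cones have none. The following claim justifies the remark made in the Introduction. It is not used in the proofs of our theorems.

\begin{claim}
If a hyperbolicity cone $K$ has no semidefinite lift, then for some positive program over $K$ the feasible set of $D$ has no semidefinite lift.
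\end{claim}
\begin{proof}
Take a basis $a_1,\dots,a_d$ of $\R^d$ in the interior of $K$, and let $c=\sum_ia_i$. The affine bijection $y\mapsto\sum_i(1-y_i)a_i$ maps the feasible set of $D$ onto a set $C\subseteq K$ that agrees with $K$ near $0$. Suppose $C$ has a lift given by $B_0$ and $B$. Consider
\[
C'=\{x:\exists t\ge0,\ \exists v,\ tB_0+B(x,v)\succeq0\}.
\]
The points obtained with $t>0$ are the positive multiples of points of $C$, and these form $K$. A point obtained with $t=0$ can be added to $0\in C$ without leaving $C$, so it also lies in $K$. Hence $K=C'$ has a semidefinite lift, a contradiction.
\end{proof}

\end{document}
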